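\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Qlb}{\overline{\mathbb Q}_l}
\newcommand{\Kb}{\overline{K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\fY}{{\mathfrak Y}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\hh}{{\mathsf h}}
\newcommand{\ww}{{\mathsf w}}
\DeclareMathOperator{\Gr}{Gr}
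\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\title[Persistence of purity]
{Persistence of purity and the weight-monodromy conjecture over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\cF$ be an $l$-adic local system of geometric origin on a smooth connected variety over a $p$-adic field, with $l\neq p$. We prove that the failure of the weight-monodromy conjecture for any stalk of $\cF$ is bounded by the Frobenius weights on any other stalk. In particular, if one stalk is pure, then all stalks satisfy the conjecture. The sheaf $\cF$ may be an arbitrary subquotient of the cohomology of a family, and no assumption is made on integral models. As an application, the conjecture holds at every $p\ne l$ for all stalks of a geometric local system over a number field which has one potentially abelian stalk, or one local monodromy with distinct eigenvalues.
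\end{abstract}

\maketitle

\section{Introduction}
\label{SectionIntroduction}

This paper compares the Galois representations attached to different members of a $p$-adic family. Let $K$ be a finite extension of $\Q_p$ with algebraic closure $\Kb$, let $k$ be the residue field of $\Kb$, and let $l\neq p$ be a prime. We always allow $K$ to be replaced by a finite extension. Thus a lisse sheaf on a variety over $\Kb$ means a lisse $\Qlb$-sheaf on a model over some finite extension of $K$, and its stalks are representations of open subgroups of $\Gal(\Kb/K)$.

Let $V$ be such a representation, and assume that the eigenvalues of a Frobenius lift are Weil numbers. The monodromy operator $N$ has degree $-2$ on the graded space $\Gr V$ of the weight filtration. Hence $\Gr V$ is a direct sum of {\em strings}: a string has a basis $x,Nx,\dots,N^{r-1}x$, where $N^rx=0$ and $x$ is homogeneous, of weight $b$ say. The {\em centre} of this string is $b-r+1$. We obtain two multisets of $\dim V$ integers: the multiset $\wt(V)$ of weights, and the multiset $\ct(V)$ of centres, a string of length $r$ being counted $r$ times. We call $V$ {\em pure} (resp.\ {\em monodromy-pure}) {\em of weight $w$} if all elements of $\wt(V)$ (resp.\ $\ct(V)$) equal $w$.

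\begin{conj}[Weight-monodromy conjecture, \cite{HodgeI}]
\label{WMC}
For a proper smooth variety $X$ over $K$, the representation $H^i(X_{\Kb},\Qlb)$ is monodromy-pure of weight $i$.
\end{conj}

For two multisets of integers with the same cardinality and the same sum, we write $a\preceq b$ if
$$\sum_i\max(a_i-e,0)\le\sum_i\max(b_i-e,0)\quad\text{for all integers }e.$$
This is the usual dominance order. We say that a lisse sheaf $\cF$ on a smooth variety $S$ is {\em of geometric origin} if, on some dense open subset $U$, it is a subquotient of $R^if_*\Qlb$ for a proper smooth morphism $f\colon X\to U$. Our main result is the following.

\begin{thm}
\label{MainTheorem}
Let $\cF$ be a lisse sheaf of geometric origin on a smooth connected variety $S$ over $\Kb$.
\begin{enumerate}
\item For all $s,t\in S(\Kb)$, we have $\ct(\cF_s)\preceq\wt(\cF_t)$.
\item If one stalk of $\cF$ is pure of weight $w$, then every stalk of $\cF$ is monodromy-pure of weight $w$.
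\end{enumerate}
\end{thm}

The second part is immediate from the first. It is a $p$-adic counterpart of two results of Deligne over finite fields: a mixed lisse sheaf which is pure at one point is pure, and a pure sheaf on a curve is monodromy-pure at the punctures (\cite{WeilII}, 1.8.12 and 1.8.4). Its hypothesis concerns only the absolute values of the Frobenius eigenvalues on one stalk of $\cF$. It is satisfied if some fibre of $f$ has good reduction, but it asks for much less. No fibre need have a smooth model, and the part of the cohomology outside $\cF$ is unrestricted. In \S\ref{SectionConsequence} we verify the hypothesis at all primes at once by class field theory, in some cases from the topological monodromy alone.

In equal characteristic, Conjecture \ref{WMC} is a theorem of Deligne \cite{WeilII} and T.~Ito \cite{Ito1}. Over $p$-adic fields it is known for abelian varieties and in dimension at most two (\cite{SGA7}, \cite{RZ}, \cite{deJong}), for certain threefolds and $p$-adically uniformized varieties (\cite{Ito2}, \cite{Ito3}), and for parts of the cohomology of unitary Shimura varieties \cite{Caraiani}. Scholze \cite{Scholze} proved it for set-theoretic complete intersections in toric varieties, and Wear \cite{Wear} for complete intersections in abelian varieties. More recent cases are hyper-K\"ahler varieties \cite{ItoZou} and semistable varieties whose log special fibre lifts to characteristic zero \cite{Nakkajima}. We do not prove Conjecture \ref{WMC} in general; Remark \ref{Limits} explains where the method stops.

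M.~Saito \cite{MSaito} showed that Conjecture \ref{WMC} follows from the standard conjectures over $k$. The Hodge standard conjecture is open, although it has recently been settled for abelian varieties (see \cite{Milne}). We replace it by a specialization argument. While \cite{Ito1} specializes the base field, we specialize the coefficient field. In \S\ref{SectionPositivity}, we spread $l$-adic cohomology of varieties over $k$ out over a valuation ring $\cO$, in such a way that Hodge positivity holds over the residue field $\kappa$. In \S\ref{SectionSpecialization}, motivic nearby cycles and the linear algebra of \S\ref{SectionLemmas} give a cohomology theory for varieties over $\Kb$, with coefficients in $\kappa$, which satisfies the weight-monodromy conjecture and a vanishing theorem. In \S\ref{SectionConstruction} we construct families to which the vanishing theorem applies. In \S\ref{SectionProof} we use them to degenerate all stalks of $\cF$ compatibly, and we show that the centres of the degenerate stalks do not depend on the point.

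\section{Strings and their centres}
\label{SectionStrings}

An {\em $N$-module} over a field of characteristic zero is a finite-dimensional graded vector space with an operator $N$ of degree $-2$. The terminology of \S\ref{SectionIntroduction} applies to $N$-modules. By convexity, $\ct(V)\preceq\wt(V)$.

An $N$-module $V$ is a representation of a Borel subgroup of $\SL_2$, so it defines a homogeneous vector bundle ${\mathcal E}(V)$ on $\PP^1$, as in the theory of twistor structures \cite{Simpson}. The functor $\mathcal E$ is exact. A string of length $r$ and centre $c$ is an irreducible representation of $\SL_2$ twisted by a character, and it gives $\cO_{\PP^1}(c)^{\oplus r}$.

\begin{lem}
\label{Strings}
\begin{enumerate}
\item The monodromy-pure $N$-modules of weight $w$ form a category equivalent to that of representations of $\SL_2$. They have no nonzero morphisms to monodromy-pure $N$-modules of smaller weight.
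\item If $V'$ is the graded object of a filtration of $V$ by submodules, then $\ct(V)\preceq\ct(V')$. The same holds if $V$ and $V'$ are the generic and special fibres of a finite free graded module with an operator $N$ over a valuation ring containing $\Q$.
\item Let $V_1,V_2$ be monodromy-pure of weight $w$, with submodules $B_i\subset Z_i\subset V_i$. Suppose that a linear isomorphism $V_1\to V_2$ maps $gB_1$ onto $gB_2$ and $gZ_1$ onto $gZ_2$ for all $g\in\SL_2$. Then $\ct(Z_1/B_1)=\ct(Z_2/B_2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the description of ${\mathcal E}(V)$. For (2), note that
$$\sum_{c\in\ct(V)}\max(c-e,0)=h^0\big({\mathcal E}(V)(-e-1)\big),$$
and that $h^0$ is subadditive and upper semicontinuous. In (3), the bundle ${\mathcal E}(Z_i/B_i)(-w)$ is the subquotient of the trivial bundle $V_i\otimes\cO_{\PP^1}$ with fibres $gZ_i/gB_i$. So the two bundles are isomorphic.
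\end{proof}

We also use Kisin's theorem \cite{Kisin}: for a lisse $l$-adic sheaf on a variety $S$ over $K$, the Galois representation on the stalk at $s$ is locally constant for the $p$-adic topology on $S(K)$. In Theorem \ref{MainTheorem}, we may therefore move $s$ and $t$ into any dense open subset.

\section{Some lemmas}
\label{SectionLemmas}

This section contains three consequences of the K\"ahler identities for normal crossing divisors. The identities go back to \cite{GNA}. The first consequence imitates the Bochner-Kodaira-Nakano formula, and the third is a form of the results of \cite{BGS}.

A {\em Lefschetz space} of dimension $n$ is a finite-dimensional graded real vector space $A=\bigoplus A^j$ with a symmetric pairing $A^j\times A^{n-j}\to\R$, written $x\cdot y$, and a self-transposed operator $L$ of degree one such that $L^{n-2j}\colon A^j\to A^{n-j}$ is bijective for $2j\le n$. Let $\hh=2j-n$ on $A^j$, let $\Lambda$ be the operator of degree $-1$ with $[L,\Lambda]=\hh$, and put
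\begin{equation}
\label{HodgeForm}
\ww=e^Le^{-\Lambda}e^L,\qquad (x,y)=(-1)^j\,x\cdot\ww y\quad(x,y\in A^j).
\end{equation}
The Lefschetz decomposition is orthogonal for this symmetric form. If $x\in A^j$ is primitive and $0\le a\le n-2j$, then $(L^ax,L^ax)$ is a positive rational multiple of $(-1)^jx\cdot L^{n-2j}x$. We call $A$ {\em polarized} if the form is positive definite. An operator $a$ of degree $e$ between Lefschetz spaces, with transpose $a^t$, has adjoint $a^*=(-1)^e\ww^{-1}a^t\ww$.

A {\em normal crossing system} consists of polarized Lefschetz spaces $A_I$ of dimension $n-|I|$, indexed by the subsets $I$ of a finite set, together with maps $\rho_i\colon A_I^j\to A^j_{I\cup\{i\}}$ for $i\notin I$ which commute with $L$. Let $\gamma_i$ be the transpose of $\rho_i$. We extend these maps by zero to odd operators on $\bigoplus_IA_I$, and we require all their supercommutators to vanish, except for $D_i:=[\rho_i,\gamma_i]$. These are the relations satisfied by the restriction and Gysin maps, with \v Cech signs, between the strata of a simple normal crossing divisor, $D_i$ being multiplication by the class of the $i$-th component.

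The operators $\rho_i,\gamma_i$ commute with $L$ and raise $\hh$ by one. So each generates a two-dimensional representation of $\mathfrak{sl}_2$ or is zero, and we get
\begin{equation}
\label{Kahler}
\rho_i^*=[\Lambda,\gamma_i],\qquad\gamma_i^*=-[\Lambda,\rho_i].
\end{equation}

\begin{lem}
\label{Bochner}
Suppose that $L=\sum c_iD_i$ with nonzero real numbers $c_i$. Then the differential $d=\sum_{c_i>0}\rho_i+\sum_{c_i<0}\gamma_i$ has no cohomology in the range $\hh<0$.
\end{lem}

\begin{proof}
Conjugating by a scalar on each $A_I$, we may replace $d$ by the first of the operators
$$d=\sum_{c_i>0}|c_i|^{1/2}\rho_i+\sum_{c_i<0}|c_i|^{1/2}\gamma_i,\qquad d'=\sum_{c_i>0}|c_i|^{1/2}\gamma_i-\sum_{c_i<0}|c_i|^{1/2}\rho_i.$$
We have $[d,d']=L$, $d^*=[\Lambda,d']$ and $d'^*=-[\Lambda,d]$. Applying $[\Lambda,-]$ to the first equality gives $[d,d^*]=[d',d'^*]-\hh$. Hence $[d,d^*]$ is positive definite where $\hh<0$.
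\end{proof}

\begin{lem}
\label{Fibre}
Suppose that there is a single index and that $\rho\gamma=0$. Then $\ker\rho=\ker\gamma\rho$ on $A_\emptyset$, and $\im\rho$ is stable under $\Lambda$.
\end{lem}

\begin{proof}
Applying $[\Lambda,-]$ to $\rho\gamma=0$ gives $\rho\rho^*=\gamma^*\gamma$. So $\im\rho$ is the orthogonal complement of $\ker\gamma$, and the latter is stable under $L=\Lambda^*$.
\end{proof}

\begin{lem}
\label{SpecialFibre}
Consider a normal crossing system in which $A_\emptyset$ is omitted, together with the relations that involve it. Put $\rho=\sum\rho_i$, $\gamma=\sum\gamma_i$ and $A_{(m)}=\bigoplus_{|I|=m}A_I$. Suppose that $\sum D_i=0$ on $A_{(2)}$. Then the subquotient $\ker\rho/\im\gamma\rho$ of $A_{(1)}$ is a polarized Lefschetz space.
\end{lem}

\begin{proof}
The subspace $A'=\ker\rho\cap\ker[\Lambda,\rho]$ of $A_{(1)}$ is stable under $L$ and $\Lambda$, so it is polarized. It is orthogonal to $\im\gamma$ by (\ref{Kahler}). Since $\im\gamma\rho$ lies in $\ker\rho$ and pairs to zero with $\ker\rho$, it suffices to prove that $\ker\rho=A'+\im\gamma\rho$.

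On $A_{(2)}$ we have $[\rho,\gamma]=0$, so the Laplacians $[\rho,\rho^*]$ and $[\gamma,\gamma^*]$ are equal. Let $\Delta$ be their common value. Take $x\in A_{(1)}$ with $\rho x=0$, and put $y=\gamma^*x$. Then $y$ is orthogonal to $\ker\Delta$. Also $\rho y=0$, because $[\rho,\gamma^*]=-[\Lambda,\rho^2]=0$. Hence $y\in\im\rho\cap\im\gamma^*$, and $y=\Delta y'$ for some $y'$ in the same space. It follows that $\gamma^*\gamma y'=y$. Thus $x-\gamma y'\in A'$ and $\gamma y'\in\im\gamma\rho$.
\end{proof}

\section{Positivity in characteristic $p$}
\label{SectionPositivity}

In this section varieties are over $k$, and $H^*$ is cohomology with coefficients in $\Q_l$. We fix an isomorphism $\Q_l(1)\cong\Q_l$. A {\em polarized variety} is a smooth projective connected variety with an ample $\Q$-divisor class $L$; products carry the sum of the polarizations. Formula (\ref{HodgeForm}) defines a $\Q_l$-valued form on $H^{2j}$, multiplicative under external products. We write $\|x\|^2=(x,x)$. For $Y$ of even dimension $n$, we write $P(Y)\subset H^n(Y)$ for the kernel of $L$, and $z_0$ for the orthogonal projection of $z\in H^n(Y)$ to $P(Y)$.

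\subsection{Motivated classes}

We use Andr\'e's {\em motivated classes} (\cite{Andre}, \S2). They are the sums of classes obtained by applying an algebraic correspondence to a primitive component of an algebraic class. They are stable under products, pull-backs and push-forwards, and they include the K\"unneth projectors and the operators $\Lambda$. Let $R\subset\Q_l$ be the $\Q$-algebra of motivated classes on a point.

\begin{thm}
\label{RealCharacter}
There is a ring homomorphism $\varphi\colon R\to\R$ such that $\varphi(\|u\|^2)\geq0$ for every motivated class $u$ on every polarized variety over $k$.
\end{thm}

Let $x\in H^{2j}(Y)$ be primitive, put $e=\dim Y-2j$, and let $h$ be the hyperplane class of $\PP^e$. The map $x\mapsto x^\natural=\sum_a(-1)^aL^ax\otimes h^{e-a}$ is an isomorphism onto $P(Y\times\PP^e)$, and it multiplies $\|\cdot\|^2$ by a positive rational number. If $x$ is a primitive component of a class $\beta$, then $x^\natural$ is a nonzero rational multiple of $(\beta\otimes h^b)_0$ for the appropriate $b$. Consequently:
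\begin{itemize}
\item every motivated class is a sum of classes $\Gamma_*(\beta_0)$, with $\Gamma$ algebraic and $\beta$ algebraic of middle degree;
\item $R$ is spanned over $\Q$ by the numbers $\|z_0\|^2$, with $z$ algebraic of middle degree;
\item it suffices to prove Theorem \ref{RealCharacter} for $u\in P(Y)$.
\end{itemize}

\subsection{A nonvanishing statement}

The geometric input is a version of Zariski's lemma on the components of a fibre.

\begin{lem}
\label{Zariski}
Let $X$ be smooth and projective of dimension $e$. Let $G=\sum a_\alpha G_\alpha$, with $a_\alpha>0$, be a divisor with simple normal crossing support. Assume that $G$ lies in a base-point-free linear system whose general member is transversal to all strata of $G$, including $X$. Let $x_\alpha\in H^{e-2}(G_\alpha)$, and put $V=\sum a_\alpha g_{\alpha*}x_\alpha\in H^e(X)$, where $g_\alpha$ is the inclusion. If $g_\alpha^*V=[G]x_\alpha$ for all $\alpha$, then $V\cdot V'=0$ for every $V'\in H^e(X)$ with $[G]V'=0$.
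\end{lem}

\begin{proof}
Let $G'$ be a general member of the system, and let $Z$ be a stratum. The universal member of the system on $Z$ is a projective bundle over $Z$. By the decomposition theorem (\cite{BBD}, 5.3.8 and 5.4.5), the image of $H^*(Z)$ in $H^*(Z\cap G')$ is the space of invariants of a semisimple monodromy representation. So the cup product is nondegenerate on it. Hence $[G]y=0$ implies $y|_{Z\cap G'}=0$, for $y\in H^*(Z)$. In particular,
\begin{equation}
\label{Agree}
V'|_{G'}=0,\qquad x_\alpha=x_\beta\ \text{ on }G_\alpha\cap G_\beta\cap G'.
\end{equation}

Resolve the pencil spanned by $G$ and $G'$ by repeatedly blowing up the intersection of $G'$ with a component of the other member. Each step lowers the sum of the multiplicities of the components meeting $G'$. We obtain $\pi\colon X'\to X$ and a morphism $X'\to\PP^1$, whose fibre over $\infty$ is $G'$ and whose fibre $F=\sum m_CC$ over $0$ has simple normal crossing support. Each $C$ either is the strict transform of some $G_\alpha$, or is exceptional and maps into some $G_\alpha\cap G'$. Let $x_C$ be the pull-back of $x_\alpha$, and put $\xi=\sum m_Ci_{C*}x_C\in H^e(X')$. Then $\pi_*\xi=V$. Since $[F]$ restricts to zero on $C$, we have
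$$\xi|_C=\sum_{C'\neq C}m_{C'}\,\gamma_{CC'}(x_{C'}-x_C),$$
where $\gamma_{CC'}$ is the Gysin map of $C\cap C'\subset C$. By (\ref{Agree}), a term vanishes if $C$ or $C'$ is exceptional. Moreover, $\pi^*G_\beta$ differs from the strict transform of $G_\beta$ by a divisor lying over $G_\beta\cap G'$. Using (\ref{Agree}) again, we see that if $C$ is the strict transform of $G_\alpha$, then $\xi|_C$ is the pull-back of
$$\sum_{\beta\ne\alpha}a_\beta\,\gamma_{\alpha\beta}(x_\beta-x_\alpha)=g_\alpha^*V-[G]x_\alpha=0.$$
The kernel of $H^e(F)\to\bigoplus H^e(C)$ has weights $<e$, so $\xi|_F=0$.

The local invariant cycle theorem (\cite{WeilII}, 3.6.1) and duality show that the kernel of the specialization map on $H^e(F)$ is the image of $H^e_F(X')$. The class $\pi^*V'$ vanishes on a smooth fibre. It therefore has the same restriction to $F$ as some class $\xi'$ supported on $F$. As $\xi$ is supported on $F$, we get $V\cdot V'=\xi\cdot\pi^*V'=\xi\cdot\xi'$. This is zero because $\xi|_F=0$.
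\end{proof}

Let $(Y,L)$ be polarized of dimension $n=2r>0$. A {\em decomposition} of $L$ is an expression $L=\sum L_a$ with ample $\Q$-divisor classes $L_a$. By the weak and hard Lefschetz theorems for a smooth divisor proportional to $L_a$, the map $LL_a\colon H^{n-2}(Y)\to H^{n+2}(Y)$ is bijective. We attach to the decomposition the operator
\begin{equation}
\label{DefJ}
Jv=-\sum_aL_ax_a,\qquad\text{where }LL_ax_a=L_av.
\end{equation}
It is motivated and self-adjoint on $H^n(Y)$. Since $LJv=-Lv$, it preserves $P(Y)$, and we regard it as an operator on $P(Y)$. For the trivial decomposition, $J=0$.

\begin{prop}
\label{Nonvanishing}
Let $z\in H^n(Y)$ be algebraic with $z_0\neq0$. There is a rational number $q$ with the following property. Let $J$ be a nonnegative rational combination of operators $(\ref{DefJ})$, and let $v\in P(Y)$ satisfy $(1+J)v=z_0$. Then
$$(z_0,v)+\tau\,(q-\|z_0\|^2)\neq0\qquad\text{for all rational }\tau>0.$$
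\end{prop}

\begin{proof}
By Kleiman's smoothing theorem (\cite{Kleiman}, 5.8), there is a smooth subvariety $Z$ of dimension $r$ with $[Z]\in\Q^\times z+\Q L^r$. It is a degeneracy locus for an ample bundle, so it is connected \cite{FL}. We may assume $z=[Z]$. Let $Y'\to Y$ be the blow-up of $Z$, with exceptional divisor $j\colon G_2\to Y'$; we omit pull-backs from the notation. Scaling $L$ and all $L_a$ by a common factor does not change $J$. So we may assume that $L$ and $L-G_2$ are very ample on $Y$ and $Y'$ respectively. Let $G_1\in|L-G_2|$ be general.

Let $\mathcal N$ be the normal bundle of $Z$, and let ${\mathcal Q}={\mathcal N}/\cO(G_2)$ on $G_2$. Let $\epsilon\in H^n(G_2)$ be the class of a fibre of $G_2\to Z$. Put
$$Q=\deg c_r({\mathcal N}\otimes L^{-1}),\qquad q=(-1)^rQ,\qquad\theta=c_{r-1}({\mathcal Q}\otimes L^{-1}).$$
Then $(L-G_2)\theta=-Q\epsilon$. The pull-back of $z$ is $j_*c_{r-1}({\mathcal Q})$, and both $z-z_0$ and $c_{r-1}({\mathcal Q})-\theta$ are divisible by $L$. Hence $z_0=Lu+j_*\theta$ for some $u\in H^{n-2}(Y')$. Put
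$$y_1=u|_{G_1},\qquad y_2=u|_{G_2}+\theta.$$
The Gysin images of $y_1$ and $y_2$ add up to $z_0$. On $G_2$ we have
$$Ly_2=(z_0\cdot z_0-Q)\,\epsilon,\qquad v|_{G_2}=(z_0\cdot v)\,\epsilon.$$
The Gysin images of $Ly_1$ and $v|_{G_1}$ are $-(z_0\cdot z_0-Q)j_*\epsilon$ and $-(z_0\cdot v)j_*\epsilon$. The Gysin map is injective on $H^n(G_1)$, by weak Lefschetz.

Suppose now that the assertion fails, that is, $z_0\cdot v=\tau(z_0\cdot z_0-Q)$. The formulas above give $L\,\tau y_i=v|_{G_i}$ for $i=1,2$. Write $J=\sum_b\sigma_bJ_b$, where $J_b$ belongs to the decomposition $L=\sum_aL_{ba}$. After adding a multiple of the trivial decomposition, we may assume that $m=\tau^{-1}+\sum\sigma_b$ is an integer. Represent each $L_{ba}$ by a rational multiple of a general hypersurface section of $Y$, and consider on $Y'$ the $\Q$-divisor
$$\sum a_\alpha G_\alpha=\tau^{-1}(G_1+G_2)+\sum_{b,a}\sigma_bL_{ba}.$$
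It has simple normal crossing support and class $mL$. Put $x_i=\tau y_i$ for $i=1,2$. On the other components take the restrictions of the classes $x_a$ in (\ref{DefJ}). Then
$$Lx_\alpha=v|_{G_\alpha},\qquad\sum a_\alpha g_{\alpha*}x_\alpha=z_0-Jv=v.$$

On $X=(Y')^m$, let $G$ be the sum of the $m$ pull-backs of this divisor. Its class is $m\sum_i{\rm pr}_i^*L$. On ${\rm pr}_i^{-1}G_\alpha$, take the external product of $x_\alpha$ in the $i$-th place with $v$ in the other places. The resulting class $V$ is $m\,v^{\otimes m}$. Since $Lv=0$, the identity $g_\alpha^*V=[G]x_\alpha$ of Lemma \ref{Zariski} holds, and it persists after clearing denominators.

The transversality hypothesis also holds. Indeed, each stratum on $Y'$ is a finite union of locally closed pieces, each smooth over a smooth locally closed subvariety of $Y$. A general hypersurface section of $Y^m$ is transversal to the products of these subvarieties.

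Taking $V'=v'^{\otimes m}$ with $v'\in P(Y)$, we obtain $(v\cdot v')^m=0$ for all $v'$. Hence $v=0$, which contradicts $z_0\neq0$.
\end{proof}

\subsection{Test data}

Call a decomposition {\em split} if, as a graded module over the classes $L_a$, the space $H^*(Y)$ is a direct sum of modules $V\otimes H^*(T,\Q)$ of the following kind. The space $V$ lies in degree $\dim Y-\dim T$ and has trivial action. The variety $T$ is a smooth projective connected complex variety whose cohomology ring is generated by ample classes, through which the $L_a$ act.

On such a summand, $J$ comes from the corresponding operator on the middle primitive cohomology of $T$. If $\dim T=2r'>0$, the classes $x_a$ in (\ref{DefJ}) are primitive on divisors proportional to $L_a$, and
$$(v,Jv)=(-1)^{r'-1}\sum_a\deg(x_a^2LL_a).$$
All classes on $T$ are of type $(j,j)$. By the Hodge-Riemann relations, this number is positive unless $L_av=0$ for all $a$, which forces $v=0$. Therefore, for a split decomposition, $J$ is annihilated by a rational polynomial with distinct nonnegative real roots, and $\ker J=P(Y)\cap\bigcap\ker L_a$.

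A {\em test datum} is a polarized variety $Y$ of positive even dimension with a split decomposition and two algebraic classes $z,u$ of middle degree, such that $L_au=0$ for all $a$ and $\|u\|^2\in\Q_{>0}$. Its {\em span} is the finite-dimensional $\Q$-subspace of $R$ spanned by the numbers $(z_0,J^iz_0)$, $i\ge0$. Its {\em value} is $g(\infty)=\|z_\infty\|^2$, where $z_\infty$ is the orthogonal projection of $z$ to $\ker J$. For rational $\sigma\geq0$, the number
$$g(\sigma)=(z_0,(1+\sigma J)^{-1}z_0)$$
lies in the span. As $\sigma\to\infty$, it tends to $g(\infty)$ in the real vector space obtained from the span by extension of scalars.

The class $u$ can always be supplied. If $W$ is polarized of even dimension $n>0$, then $W^+=W\times(\PP^1)^n$ carries the primitive class $u=\sum_a(-1)^aL^ah^{n-a}$, where $h=\sum h_i$, and $\|u\|^2>0$. We replace a class $z$ on $W$ by $z\otimes(h_1-h_2)\cdots(h_{n-1}-h_n)$. This multiplies the norms of its Lefschetz components by positive rational numbers. Below we make this replacement without further mention.

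\begin{lem}
\label{Cramer}
If $y\in P(Y)$ is motivated, then $\|y\|^2$ is a nonnegative rational combination of values of test data.
\end{lem}

\begin{proof}
Consider a product $\prod_{a=1}^eW_a$ of even-dimensional polarized varieties. The decomposition with $L_a=(L+L_{W_a})/(e+1)$ is split, the varieties $T$ being products of projective spaces, and $\ker J=\bigotimes P(W_a)$. So the norm of the projection of an algebraic class to $\bigotimes P(W_a)$ is a positive multiple of a value.

Write $y=\Gamma\beta$, where $\beta\in V=\bigoplus P(W_a)$ and $\Gamma\colon V\to P(Y)$ have components which are such projections. The identity of $V$ is also of this kind. Let $b=\dim V$, and let $\Alt$ be the antisymmetrizer on $V^{\otimes b}$, a self-adjoint projector of rank one. By Cramer's rule,
$$(\Alt\otimes1)\circ(\beta\otimes{\rm id}^{\otimes(b-1)}\otimes\Gamma)\circ\Alt=\pm b^{-1}\Alt\otimes\,y$$
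as maps $V^{\otimes b}\to V^{\otimes b}\otimes P(Y)$. Regard both sides as tensors. The right side has norm $b^{-2}\|y\|^2$. The left side is an orthogonal sum of projections of algebraic classes on products of $Y$ and the $W_a$.
\end{proof}

\begin{lem}
\label{Bounded}
Every finite subset of $R$ lies in a $\Q$-subspace $U$ spanned by elements $1,x_1,\dots,x_e$ with the following property. There are rational numbers $n_i$ such that $1$, $x_i$ and $n_i-x_i$ are positive rational multiples of values of test data whose spans lie in $U$.
\end{lem}

\begin{proof}
Let $z$ be algebraic of middle degree on a polarized variety $W$ of dimension $n=2r>0$. Let $z=\sum L^az_a$ be its Lefschetz decomposition, and let $U(z)$ be the span of $1$ and the numbers $\|z_a\|^2$. For $z'=z\otimes h^a$ on $W\times\PP^{2a}$, we have $U(z')\subset U(z)$, and $\|z'_0\|^2$ is a positive rational multiple of $\|z_a\|^2$. Hence any finite subset of $R$ lies in a finite sum $U$ of spaces $U(z)$ which is spanned by $1$ and the corresponding numbers $x=\|z_0\|^2$. The trivial decomposition realizes each $x$, and the class $h_1-h_2$ on $\PP^1\times\PP^1$ realizes $1$.

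It remains to realize $n_0-x$ for some $n_0\in\Q$, with span in $U(z)$. As in the proof of Proposition \ref{Nonvanishing}, we may assume that $z=[Z]$ with $Z$ smooth, and that a member $G\in|L|$ contains $Z$ and has only finitely many singular points. For general $G'\in|L|$, the intersection $B=G\cap G'$ is smooth. Let $w=[Z\cap G']\in H^{n-2}(B)$, and write $z=z_0+Ly$. The Gysin image of $w$ is $Lz=L^2y$. Hence $w'=w-y|_B$ has Gysin image zero, and
\begin{equation}
\label{Complement}
z\cdot z-w\cdot w=z_0\cdot z_0-w'\cdot w'.
\end{equation}

Let $X\subset W\times\PP^1$ be the blow-up of $B$. It is a smooth ample divisor of class $L+h$. We polarize it by $L+h=\frac13(2L+h)+\frac13(L+2h)$. By the Lefschetz theorems, $H^*(X)$ is the orthogonal sum of its vanishing part and of $H^*(W\times\PP^1)/\ker(L+h)$. The vanishing part is killed by $L$ and $h$. The other summand is the sum over $b$ of $H^{n-b}_{\rm prim}(W)\otimes H^*(T_b)$, where $T_b\subset\PP^b\times\PP^1$ is a smooth divisor of type $(1,1)$. So the decomposition is split. For the class $u$ we take the pull-back of the one on $W$.

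Let $j$ be the inclusion of the exceptional divisor, and consider the algebraic class
$$j_*w=j_*w'+(L-h)\sum_{a\geq1}L^{a-1}z_a.$$
The first term lies in the vanishing part, and the $a$-th term of the sum lies in $z_a\otimes H^*(T_{2a})$. By (\ref{Complement}), the value of this datum is
$$\|j_*w'\|^2=(-1)^r(z\cdot z-w\cdot w)-x,$$
and its span lies in $U(z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RealCharacter}]
Let $\cP\subset R$ be the set of nonnegative rational combinations of the numbers $\|y\|^2$, with $y\in P(Y)$ motivated. It is closed under sums and products, and it contains all squares and all values of test data. By Lemma \ref{Bounded}, for each $x\in R$ there is an integer $n$ with $n\pm x\in\cP$. We claim that $-1\notin\cP$. Granting this, $\cP$ maps into the nonnegative elements of an ordered integral quotient of $R$ (\cite{BCR}, \S4.3). Every element of that quotient is bounded by an integer, and we let $\varphi$ be the standard part.

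Suppose that $-1\in\cP$. By Lemma \ref{Cramer}, $-1$ is a positive combination of values. Apply Lemma \ref{Bounded} to a set containing bases of the spans of these data. We obtain a finite-dimensional space $U\ni1$ and finitely many test data $(Y_i,J_i,z_i,u_i)$ with spans in $U$, whose values $g_i(\infty)$ generate $U$ as a convex cone. Fix a rational $\sigma$ so large that the $g_i(\sigma)$ still generate $U$ as a cone.

On $B=(\PP^1)^4$, put $a=h_1+h_2$ and $b=h_3+h_4$. Let $J_B$ be the operator attached in the proof of Lemma \ref{Cramer} to the product $(\PP^1)^2\times(\PP^1)^2$. The primitive classes
$$u^\circ=(h_1-h_2)(h_3-h_4),\qquad u'=a^2-ab+b^2$$
are orthogonal and have positive norms. We have $J_Bu^\circ=0$. We also have $J_Bu'=cu'$ with $c\in\Q_{>0}$, since $u'$ spans the middle primitive part of $\Q[a,b]\cong H^*(\PP^2\times\PP^2)$. On $Y=\prod_i(Y_i\times B)$, put
$$z=\sum_i\,(z_i\otimes u')\otimes\bigotimes_{j\neq i}(u_j\otimes u^\circ).$$
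The class $z_0$ is obtained by replacing each $z_i$ by its primitive projection. So $z_0\ne0$ and $\|z_0\|^2=\sum c_ig_i(0)\in U$, for certain $c_i\in\Q_{>0}$. Let $q$ be given by Proposition \ref{Nonvanishing}.

A decomposition of the polarization of one factor of $Y$ extends to $Y$: distribute the other polarizations equally among its terms. On the tensor product of the primitive parts of the factors, the new operator (\ref{DefJ}) acts through that factor alone. Given rational numbers $t_i\in(0,1]$, let $J$ be the sum over $i$ of $\sigma t_i^{-1}J_i$ and of $c^{-1}(t_i^{-1}-1)J_B$, the latter acting on the $i$-th copy of $B$. On the $i$-th term of $z_0$, the operator $1+J$ acts as $t_i^{-1}(1+\sigma J_i)$. Thus Proposition \ref{Nonvanishing} gives
$$\sum_it_ic_ig_i(\sigma)+\tau\,(q-\|z_0\|^2)\neq0$$
for all such $t_i$ and all rational $\tau>0$. But $\|z_0\|^2-q\in U$ can be written as $\sum t'_ic_ig_i(\sigma)$ with positive rational $t'_i$. Taking $\tau$ small and $t_i=\tau t'_i$, we reach a contradiction.
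\end{proof}

\subsection{Specializing the coefficients}

Fix $\varphi$, and let $R_0\subset\R$ be the field of fractions of $\varphi(R)$. Call a motivated class $u$ {\em negligible} if $\varphi(u\cdot u')=0$ for all motivated $u'$. Let $A^j(Y)$ be the space of motivated classes of degree $2j$ modulo negligible ones, tensored with $R_0$. The form (\ref{HodgeForm}) on it is nonnegative and nondegenerate, hence positive definite. By considering Gram matrices, we see that $A^j(Y)$ is finite-dimensional. Thus $A(Y)\otimes\R$ is a polarized Lefschetz space.

Let $\cC$ be the category of pure motives over $k$ built from the correspondences $A(Y\times Y')$. It is graded by weight, and it is semisimple abelian by Jannsen's argument \cite{Jannsen}. Every simple object $V$ is isomorphic to a Tate twist of its dual. Indeed, if $e\in A(Y\times Y)$ is a projector defining $V$, then $(e,e)\neq0$ shows that $V$ pairs nontrivially with $\ww V$.

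The next argument uses invariant theory in the manner of O'Sullivan's work on tensor categories (see \cite{AndreKahn}).

\begin{lem}
\label{Lattice}
There are an algebraically closed field $\Omega\supset\Qlb$, a valuation ring $\cO\supset R$ of $\Omega$ with residue field $\kappa\supset R_0$, and lattices $H^i(Y,\cO)\subset H^i(Y)\otimes\Omega$ for all smooth projective $Y$, with the following properties. The lattices are compatible with K\"unneth isomorphisms and Poincar\'e duality. They contain the motivated classes, and negligible classes vanish in $H^i(Y,\kappa)=H^i(Y,\cO)\otimes\kappa$.
\end{lem}

\begin{proof}
Choose bases of all the spaces $H^i(Y)$, and let $G$ be the product of the corresponding general linear groups over $\Q$. Let $\Omega$ be an algebraic closure of the function field of $G$ over $\Qlb$. The generic element of $G$ provides new bases over $\Omega$.

A {\em motivated tensor} is an element of a tensor product of these spaces and their duals which corresponds to a motivated class on the product variety. Let $B\subset\Omega$ be the $\Q$-span of the coordinates of all motivated tensors in the new bases. It is a ring containing $R$, on which $G$ acts algebraically. The coordinates of the negligible tensors span an ideal $\mathfrak a$.

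By the first fundamental theorem of invariant theory, the Reynolds operator sends a coordinate of a tensor to a rational combination of its complete contractions. It fixes $R$. Hence ${\mathfrak a}\cap R=\ker\varphi$. Choose a prime ${\mathfrak P}\supset{\mathfrak a}$ with ${\mathfrak P}\cap R=\ker\varphi$, and a valuation ring $\cO$ of $\Omega$ dominating $B_{\mathfrak P}$. The lattices spanned by the new bases have the required properties, since the K\"unneth and duality isomorphisms and their inverses are motivated tensors.
\end{proof}

In particular, $H^*(-,\kappa)$ is an exact tensor functor on $\cC$.

\section{A specialization of $l$-adic cohomology}
\label{SectionSpecialization}

Let $h(Y)$ denote the cohomological motive of a variety $Y$, in the category of constructible motives with rational coefficients. We use the following facts.

\begin{itemize}
\item[(M1)] Nearby cycles define an exact tensor functor $M\mapsto(\Psi M,N)$ from motives over $\Kb$ to motives over $k$ with an operator $N\colon\Psi M\to\Psi M(-1)$. The $l$-adic realization of $(\Psi M,N)$ is that of $M$, with its monodromy operator. For a Tate curve, $\Psi h^1$ is a shift of $\one\oplus\one(-1)$, with $N\neq0$ (\cite{BGV}, \S4; \cite{Ayoub}, \S\S10--11).
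\item[(M2)] Bondarko's weight complex is an exact tensor functor from motives over $k$ to the bounded homotopy category of Chow motives. The $l$-adic cohomology of the weight complex computes the graded pieces of the weight filtration (\cite{Bondarko}, \cite{Aoki}).
\item[(M3)] Let $Y$ have a projective strictly semistable model with special fibre $Y_k$. The fibre $\chi$ of $N$ on $\Psi h(Y)$ is the motive $i^*j_*h(Y)$. Its weight complex is obtained by joining the Gysin complex and the \v Cech complex of the strata of $Y_k$ by the map $i^*i_*=-\gamma\rho$. The composite $h(Y_k)\to\chi\to\Psi h(Y)$ is the specialization map, which respects products, Chern classes and traces (\cite{BGV}, \S4).
\end{itemize}

Let $M$ be a motive over $\Kb$. Apply $H^*(-,\cO)$ to the weight complex of $\Psi M$, and put $H^w$ of its $a$-th term in degree $a+w$ and Frobenius weight $w$. We obtain a bounded complex of finite free graded $\cO$-modules with an operator $N$. Write $\bH^i(M,\cO)$, $\bH^i(M,\Omega)$ and $\bH^i(M,\kappa)$ for the cohomology of this complex and of its two fibres. Then
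\begin{equation}
\label{GenericFibre}
\bH^i(M,\Omega)=\Gr H^i(M,\Q_l)\otimes\Omega.
\end{equation}
The same construction in $\cC$ gives an object $\cH^i(M)$ of $\cC$ with an operator $N$, whose realization over $\kappa$ is $\bH^i(M,\kappa)$. Such objects are direct sums of strings of Tate twists of simple objects, so we can speak of their centres. We write $\cH^i(Y)$ for $\cH^i(h(Y))$. This theory satisfies the K\"unneth formula and Poincar\'e duality. For $Y$ smooth and projective over $\Kb$, put
$$A^j(Y)=\Hom_N\big(\one,\cH^{2j}(Y)(j)\big)\otimes_{R_0}\R.$$

Call a smooth projective $Y$ with an ample class $L$ {\em admissible} if a multiple of $L$ extends to an ample class on a projective strictly semistable model. It is enough to have such an extension on a projective log smooth model with trivial log structure on $Y$. Indeed, such a model becomes strictly semistable after a finite extension and a log blow-up (\cite{KKMS}, \cite{TSaito}). In particular, products of admissible varieties are admissible.

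\begin{prop}
\label{Purity}
Let $Y$ be smooth and projective over $\Kb$.
\begin{enumerate}
\item The object $\cH^i(Y)$ is monodromy-pure of weight $i$.
\item If $(Y,L)$ is admissible, then $A(Y)$ is a polarized Lefschetz space, and $L$ satisfies hard Lefschetz on $\cH^*(Y)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $(Y,L)$ is admissible. Apply Lemma \ref{SpecialFibre} to the spaces $A(-)\otimes\R$ of the strata of $Y_k$, and put ${\mathcal D}=\ker\rho/\im\gamma\rho$. By (M3), we have exact sequences
$$0\to\Hom_\cC\big(\one,\operatorname{coker}(N|\cH^{2j-1}(Y))(j-1)\big)\otimes\R\to{\mathcal D}^j\to A^j(Y)\to0,$$
where the cokernel is regarded as a quotient of $\cH^{2j-1}(Y)$. The map ${\mathcal D}\to A(Y)$ respects $L$ and the pairings, and the pairing on $\mathcal D$ is nondegenerate. So the map is bijective, and $A(Y)$ is polarized. Moreover:
\begin{equation}
\label{NoTop}
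\text{no string in }\cH^{2j-1}(Y)\text{ has top term }\one(1-j).
\end{equation}
By de Jong's theorem (\cite{deJong}, 6.5), the motive of any smooth projective variety is a direct summand of that of an admissible one. So (\ref{NoTop}) holds for all $Y$.

Suppose that (1) fails. By duality, some $\cH^i(Y)$ contains a string of centre $i-\delta$ with $\delta>0$. Simple objects of $\cC$ are self-dual up to twist. Hence the tensor square of this string contains $\one(\delta-i)$ as a direct summand. For a Tate curve $E$, the object $\cH^{2\delta-1}(E^{2\delta-1})$ contains a string with top term $\one(1-2\delta)$. The product of these strings violates (\ref{NoTop}) for $Y^2\times E^{2\delta-1}$ and $j=i+\delta$. This proves (1).

The monodromy-pure objects of a given weight form a semisimple category whose simple objects are self-dual up to twist. Let $(Y,L)$ be admissible of dimension $n$, and decompose $\cH^*(Y)$ into $L$-strings of simple objects. An $L$-string centred in degree $n+c$ produces $L$-strings in $A(Y\times Y)$ centred in degree $2n+2c$. As $A(Y\times Y)$ satisfies hard Lefschetz, $c=0$.
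\end{proof}

Let $D=\sum D_i$ be a simple normal crossing divisor on a smooth projective variety $Y$ of dimension $n$, with strata $D_I$; we allow the smooth divisors $D_i$ to be disconnected. Partition the $D_i$ into two divisors $D_!$ and $D_*$. Let $h(Y;D_!,D_*)$ be the motive of the relative cohomology of the pair $(Y-D_*,\,D_!-D_*)$. The \v Cech and Gysin triangles give a spectral sequence
\begin{equation}
\label{Strata}
E_1^m=\bigoplus_I\cH^{m-|I|}(D_I)(-|I_*|)\ \Rightarrow\ \cH^m\big(h(Y;D_!,D_*)\big).
\end{equation}
Here $m$ is the total degree, $I=I_!\sqcup I_*$, and the filtration degree is $|I_!|-|I_*|$. The differential $d_1$ is the sum of the $\rho_i$ for $D_i\subset D_!$ and of the $\gamma_i$ for $D_i\subset D_*$. It preserves the weights of the monodromy-pure terms, and the higher differentials lower them. So the sequence degenerates at $E_2$. The abutment thus has an increasing filtration $W$ with $\Gr^W_j$ monodromy-pure of weight $j$. This filtration should not be confused with the grading by Frobenius weights.

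\begin{prop}
\label{Vanishing}
Assume that $Y$ and all the strata $D_I$ are admissible for the restrictions of one class $L$.
\begin{enumerate}
\item Suppose that $L=\sum c_iD_i$ in $A^1(Y)$, with $c_i>0$ on $D_!$ and $c_i<0$ on $D_*$. Then $\cH^m(h(Y;D_!,D_*))=0$ for $m<n$.
\item Suppose that $D$ is smooth with trivial normal bundle. Then the kernel of $\cH^*(Y)\to\cH^*(D)$ is the kernel of multiplication by $[D]$, and its image is stable under $\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P$ be a simple monodromy-pure object which occurs in the cohomology of a stratum $Z$. By Proposition \ref{Purity} (2), a twist of $P$ is a direct summand of the middle primitive cohomology of an admissible variety $T=Z\times\PP^e$. For a monodromy-pure $V$, put $A_P(V)=\Hom_N(\one,V\otimes P(j))\otimes\R$ if $V\otimes P$ has weight $2j$, and put $A_P(V)=0$ if that weight is odd. The functor $A_P$ is exact, and $A_P(P)\neq0$.

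The space $A_P(\cH^*(D_I))$ is a subspace of $A(D_I\times T)$ stable under $L,\Lambda,\hh$, and these operators act through $D_I$ alone. So these spaces form a normal crossing system, in which $\hh=m-n$ on $A_P(E_1^m)$. Apply Lemmas \ref{Bochner} and \ref{Fibre} for every $P$.
\end{proof}

For a smooth projective connected curve $C$, the proof of Proposition \ref{Purity} shows that $A^0(C)$, hence also $A^1(C)$, is one-dimensional. So all points of $C$ have the same class in $A^1(C)$. Consequently all fibres of a morphism $Y\to C$ have the same class in $A^1(Y)$.

\section{A construction using towers of curves}
\label{SectionConstruction}

We need families all of whose fibre powers are admissible. Following de Jong \cite{deJong}, we build them from curves. Fix an integer $\nu\geq3$ prime to $p$. Call $U'\to U$ {\em elementary} if $U'$ is the complement of at least three disjoint sections in a smooth projective family of connected curves, and if:
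\begin{itemize}
\item[(a)] the $\nu$-torsion of the relative Jacobian is constant;
\item[(b)] $\Omega^1_{U'/U}$ is trivial;
\item[(c)] some unit on $U'$ defines a finite morphism $U'\to U\times\Gm$.
\end{itemize}
A {\em tower} is a composite of elementary morphisms. In this section $S$ is a smooth connected affine curve over $\Kb$, and a bar denotes the smooth compactification of a curve.

\begin{lem}
\label{TowerExists}
Let $X\to S$ be dominant of relative dimension $n$, with $X$ integral. There are an affine curve $S'$ \'etale over $S$, a tower $U\to S'$ of relative dimension $n$, and a dominant $S$-morphism $U\to X$.
\end{lem}

\begin{proof}
The case $n=0$ is clear. For $n>0$, choose a subfield $\Phi\supset\Kb(S)$ of $\Kb(X)$ over which $\Kb(X)$ is the function field of a geometrically connected curve. Choose a nonzero differential form on this curve, and a function with at least three distinct zeros and poles, among which are all zeros and poles of the form. Enlarge $\Phi$ by a finite extension so that these points and the $\nu$-torsion become rational. Remove the zeros and poles of the function, spread out over a model of $\Phi$, and apply induction to that model.
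\end{proof}

\begin{lem}
\label{Models}
Let $U\to S$ be a tower. Then $U=Y-D$, where $Y\to S$ is smooth and projective with a relatively ample class $L$, and $D$ is a relative simple normal crossing divisor, such that the following holds. Replace $S$ by any connected affine curve \'etale over it, and let $s,t\in S(\Kb)$ and $m\geq1$. Then the fibre power $Y^m_S$ has a smooth projective compactification $Y_m\to\overline S$ with an ample class $L_m$ such that:
\begin{enumerate}
\item the closures of the pull-backs of $D$ and the fibres over $\{s,t\}\cup(\overline S-S)$ support a simple normal crossing divisor;
\item $Y_m$ and all strata of this divisor are admissible for $L_m$;
\item $L_m$ is the sum of a combination of components of this divisor and a class from $\overline S$, and its restriction to $Y^m_S$ is a multiple of $\sum_i{\rm pr}_i^*L$ modulo classes from $S$.
\end{enumerate}
Moreover, some unit $\phi$ on $U$ has nonzero order along every component of $D$.
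\end{lem}

\begin{proof}
Choose a regular semistable model $\fS$ of $\overline S$ on which the punctures give disjoint sections. Give it the log structure defined by these sections and the special fibre. We construct, one floor at a time, a projective log smooth morphism $\fY\to\fS$ with $\fY$ regular, with simple normal crossing boundary and interior $U$, and with a relatively ample line bundle trivial on $U$.

Suppose this has been done for one floor. By (a), the next family of pointed curves has stable reduction at the generic points of the boundary (\cite{SGA7}, IX, 4.7). It therefore extends to a stable pointed curve (\cite{dJO}, \cite{Mochizuki}), which is log smooth over the base. Its relative log canonical bundle is relatively ample, and it is trivial on the interior by (b). Now resolve the total space by a log blow-up (\cite{KKMS}, \cite{Niziol}). A log blow-up is log \'etale and has a relatively ample bundle trivial on the interior. This completes the induction. Let $(Y,D,L)$ be the restriction to $S$.

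Given an \'etale curve over $S$ and points $s,t$ on it, choose a regular semistable model $\fS'\to\fS$ on which $s$, $t$ and the punctures give disjoint sections. Include all these sections in the log structure. The product $\fY\times_\fS\cdots\times_\fS\fY\times_\fS\fS'$, taken among fine saturated log schemes, is projective and log smooth. Resolve it by a log blow-up which leaves the regular cones unchanged, and hence leaves $Y^m_S$ unchanged. Let $Y_m$ be the generic fibre.

The sum of the pull-backs of the relatively ample bundles and of a sufficiently ample bundle on $\fS'$, corrected by a small exceptional divisor, is ample on the resolution. It defines $L_m$, and (1) and (3) hold. The closure of each stratum is log smooth for the log structure defined by its special fibre alone. This gives (2).

Finally, by (c), $U$ is finite over $S\times\Gm^n$. So along each component of $D$ one of the $n$ coordinates has nonzero order. Take for $\phi$ a general monomial in these coordinates.
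\end{proof}

\section{Proof of Theorem \ref{MainTheorem}}
\label{SectionProof}

Let $U\to S$ be a tower of relative dimension $n$, with $Y,D,\phi$ as in Lemma \ref{Models}. Let $D_!$ be the reduced divisor of zeros of $\phi$, and $D_*$ that of its poles. For $x\in S(\Kb)$, put $M_x=h(Y_x;D_{!,x},D_{*,x})$.

The class $L$ on $Y_x$ is a combination of the components of $D_x$. After adding a large multiple of ${\rm div}\,\phi$, we may apply Proposition \ref{Vanishing} (1), which gives $\bH^i(M_x,\kappa)=0$ for $i<n$. Replacing $\phi$ by $\phi^{-1}$ and using duality, we get the same for $i>n$. Hence $\bH^*(M_x,\cO)$ is concentrated in degree $n$, and
$$V_x:=\bH^n(M_x,\cO)$$
is free. This is an analogue of Beilinson's basic lemma \cite{Beilinson}. By (\ref{GenericFibre}), the relative $l$-adic cohomology of the family of pairs is a single lisse sheaf $\cM$ in degree $n$, and $V_x$ is a lattice in $\Gr\cM_x\otimes\Omega$.

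Call a lisse sheaf on a smooth curve {\em good} if every subquotient of its pull-back to every connected \'etale curve satisfies the inequality of Theorem \ref{MainTheorem} (1).

\begin{prop}
\label{MainProp}
The sheaf $\cM$ is good.
\end{prop}

\begin{proof}
Replace $S$ by an \'etale curve. Let ${\mathcal B}\subset{\mathcal Z}\subset\cM$ be lisse subsheaves, put $\cF={\mathcal Z}/{\mathcal B}$, and let $s,t\in S(\Kb)$. The geometric constituents of $\cM$ occur in the cohomology of smooth projective families, so their determinants have finite order (\cite{HodgeII}, 4.2.8). After a finite \'etale cover, we may assume that $\det{\mathcal Z}$ and $\det{\mathcal B}$ are geometrically constant. Below, $x$ denotes $s$ or $t$. Let $B_x\subset Z_x\subset V_x$ be the saturated submodules defined by $\mathcal B$ and $\mathcal Z$. A bar over a module denotes reduction to $\kappa$.

\smallskip
{\em Step 1. Flat tensors have the same divisibility at $s$ and $t$.}
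On $Y_m$, let $D^m_!$ and $D^m_*$ be the closures of the sums of the pull-backs of $D_!$ and $D_*$. Let $F_\infty$ be the reduced preimage of $\overline S-S$, and let $F_x=Y_x^m$ be the fibre over $x$. There is an exact triangle
$$h(Y_m;D^m_!+F_x,D^m_*+F_\infty)\to h(Y_m;D^m_!,D^m_*+F_\infty)\xrightarrow{\,r_x\,}M_x^{\otimes m}.$$
Denote its middle term by $M_m$.

Add to $L_m$ a large multiple of the divisor of $\prod_i{\rm pr}_i^*\phi$. Then add a much larger multiple of the pull-back of $\sum_{y\in\overline S-S}(x-y)$. All fibres have the same class, so we obtain an expression for $L_m$ in $A^1(Y_m)$ with positive coefficients on $D^m_!+F_x$ and negative coefficients on $D^m_*+F_\infty$. Since $\dim Y_m=mn+1$, Proposition \ref{Vanishing} (1) shows that the first term of the triangle has no $\kappa$-cohomology in degrees $\leq mn$. Its $\cO$-cohomology therefore vanishes in degree $mn$ and is torsion-free in degree $mn+1$. Hence
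\begin{equation}
\label{Saturated}
r_x\colon\bH^{mn}(M_m,\cO)\to V_x^{\otimes m},\qquad r_x\colon\bH^{mn}(M_m,\kappa)\to\overline V{}_x^{\otimes m}
\end{equation}
are both injective, and the first has torsion-free cokernel.

Take $m={\rm rank}\,{\mathcal Z}$. The sheaf $\det{\mathcal Z}$ defines a Galois-stable line in
$$H^0(S,\cM^{\otimes m})=H^{mn}(M_m,\Qlb),$$
and hence a line in $\bH^{mn}(M_m,\Omega)$. Choose a generator whose image under $r_s$ is a primitive vector of $V_s^{\otimes m}$. By (\ref{Saturated}), it is a primitive vector of $\bH^{mn}(M_m,\cO)$, and its image under $r_t$ is primitive as well. Its reduction is a class $\zeta\in\bH^{mn}(M_m,\kappa)$ such that $r_x\zeta$ spans $\bigwedge^m\overline Z_x$, for both $x=s$ and $x=t$.

\smallskip
{\em Step 2. Passage to the strata.}
The map $r_x$ is induced by a morphism of the spectral sequences (\ref{Strata}), so it respects $W$. Over $\kappa$, it remains injective on $\Gr^W$. Indeed, suppose this is known in weights $<j$. By the snake lemma, the kernel on $\Gr^W_j$ embeds in the cokernel on $W_{j-1}$. The former is monodromy-pure of weight $j$, and the latter is an extension of monodromy-pure modules of smaller weights. So the kernel is zero by Lemma \ref{Strings} (1).

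Put
$$B'_x=\Gr^W\overline B_x\ \subset\ Z'_x=\Gr^W\overline Z_x\ \subset\ V'_x=\Gr^W\overline V_x.$$
Let $E_x=\bigoplus_I\bH^*(D_{I,x},\kappa)$ be the $E_1$-term of (\ref{Strata}) for $M_x$, so that $V'_x$ is the cohomology of $(E_x,d_1)$. By Proposition \ref{Purity} (1) and Lemma \ref{Strings} (1), the group $\SL_2$ acts on $E_x$ and on $V'_x$.

Call a pair in $E_s^{\otimes m}\times E_t^{\otimes m}$ {\em global} if it is the pair of restrictions of a class in the direct sum of the $\kappa$-cohomology groups of the strata of $D^m_!+D^m_*$ in $Y_m$. These strata compactify the fibre products over $S$ of the $D_I$. Global pairs are stable under the diagonal action of $\SL_2$.

The leading term of $\zeta$ in $\Gr^W$ is represented by an $E_1$-cocycle. By the injectivity just proved, it maps to the leading term of $r_x\zeta$, which spans $\bigwedge^mZ'_x$. The strata contained in $F_\infty$ do not meet $F_x$. So there is a global pair $(z_s,z_t)$ of cocycles such that the class of $z_x$ spans $\det Z'_x$. In the same way we obtain a global pair $(b_s,b_t)$ for $B'_x$.

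\smallskip
{\em Step 3. Comparison of the two fibres.}
A cycle on a fibre product over $S$ extends to the compactifications, and it acts compatibly with restriction to the fibres over $s$ and $t$. Hence global pairs are stable under tensor products, permutations and contractions, taken with Koszul signs, and they include the classes of relative algebraic cycles. In particular, identifying $E_x$ with its dual by Poincar\'e duality, the operators $L$ and $d_1$ and the projectors onto the cohomology of the individual strata are global.

The fibres $F_s$ and $F_t$ have the same class. By Proposition \ref{Vanishing} (2), applied to each stratum, we get:
\begin{equation}
\label{Faithful}
\text{for a global pair }(a_s,a_t),\text{ we have }a_s=0\iff a_t=0.
\end{equation}
Thus global pairs form the graph of a bijection between subspaces of $E_s^{\otimes m}$ and $E_t^{\otimes m}$. The bijection respects cohomological degrees and commutes with $\sum_i{\rm pr}_i^*L$. By the same proposition, both subspaces are stable under the corresponding operator $\Lambda$, so the bijection commutes with it.

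Applying this with $m=2$ to the diagonal, we find that the pair of operators $\Lambda$ on $E_s$ and $E_t$ is global. Hence so are $[L,\Lambda]$ and all the K\"unneth projectors. This is the mechanism of Andr\'e's deformation principle (\cite{Andre}, \S5). In particular, Koszul signs may now be ignored, and taking traces gives $\dim E_s=\dim E_t$.

Consider the finite family of global pairs consisting of all these projectors, of $d_1$, and of bases of the $\SL_2$-modules generated by $(z_s,z_t)$ and $(b_s,b_t)$. After identifying $E_s$ and $E_t$ with one vector space $E$, it gives two points $\xi_s,\xi_t$ of a sum of tensor representations of $\GL(E)$. Every equivariant polynomial map from this sum to a tensor representation is a linear combination of tensor products, permutations and contractions. By (\ref{Faithful}), such a map vanishes at $\xi_s$ if and only if it vanishes at $\xi_t$. So the two orbits have the same closure, and they coincide.

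We obtain an isomorphism $E_s\to E_t$ which respects all the tensors in the family. It induces isomorphisms $\Gr^W_j\overline V_s\to\Gr^W_j\overline V_t$. Since it takes $gz_s$ to $gz_t$ and $gb_s$ to $gb_t$, it takes $gZ'_s$ to $gZ'_t$ and $gB'_s$ to $gB'_t$, for every $g\in\SL_2(\kappa)$. Applying Lemma \ref{Strings} (3) for each $j$, and Lemma \ref{Strings} (2), we conclude that
$$\ct(\cF_s)\preceq\ct(\overline Z_s/\overline B_s)\preceq\ct(Z'_s/B'_s)=\ct(Z'_t/B'_t)\preceq\wt(Z'_t/B'_t)=\wt(\cF_t).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
By Kisin's theorem, we may shrink $S$ and assume that $\cF$ is a subquotient of $R^if_*\Qlb$ on $S$. Joining $s$ and $t$ by an irreducible curve, we may assume that $S$ is a curve.

Good sheaves are stable under subquotients and Tate twists, and under extensions by Lemma \ref{Strings} (2). By Kisin's theorem, goodness can be checked after any dominant \'etale base change. We prove by induction on $n$ that, for every separated morphism $f\colon X\to S$ of finite type and relative dimension $\le n$, the sheaves $R^if_!\Qlb$ are good where they are lisse.

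By induction, we may add or remove closed subsets of smaller relative dimension, and assume that $X$ is integral. Take a tower $U$ dominating $X$, by Lemma \ref{TowerExists}. A dense open subset of $U$ is finite \'etale over a dense open subset of $X$. Using the trace map, it suffices to treat $U$, or equivalently its compactification $Y$. The $l$-adic form of (\ref{Strata}) shows that the relative cohomology of $Y$ differs from $\cM$ only by subquotients of twists of the cohomology of the smaller strata. These are good by induction, and $\cM$ is good by Proposition \ref{MainProp}.
\end{proof}

\begin{rem}
\label{Limits}
Proposition \ref{Purity} does not imply Conjecture \ref{WMC}, because $\bH^*(Y,\cO)$ might have torsion. In that case $H^i(Y,\Q_l)$ degenerates only to a subquotient of the monodromy-pure module $\bH^i(Y,\kappa)$, and subquotients need not be monodromy-pure. We cannot exclude this. The proof above shows that the centres of a suitable degeneration are constant in a family, so that one pure stalk determines them.
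\end{rem}

\section{Some consequences}
\label{SectionConsequence}

\subsection{Families over $p$-adic fields}

\begin{cor}
\label{Families}
Let $f\colon X\to S$ be proper and smooth, with $S$ smooth and connected over $\Kb$. Suppose that, for one point $t$, all Frobenius weights on $H^i(X_t,\Qlb)$ lie in $[i-e,i+e]$. Then, for every $s$, all centres of $H^i(X_s,\Qlb)$ lie in $[i-e,i+e]$. If $e=0$, then Conjecture \ref{WMC} holds in degree $i$ for every fibre of $f$.
\end{cor}

\begin{proof}
If $a\preceq b$, then all elements of $a$ lie between the least and the greatest element of $b$.
\end{proof}

\subsection{Families over number fields}

Let $E$ be a number field, $S$ a smooth geometrically connected variety over $E$, and $f\colon X\to S$ a proper smooth morphism. Let $\cF$ be a subquotient of $R^if_*\Qlb$.

\begin{prop}
\label{NumberFields}
Assume one of the following conditions.
\begin{enumerate}
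\item For some closed point $t\in S$, the semisimplification of $\cF_t$ is potentially abelian.
\item $S$ is a curve, and the local monodromy of $\cF$ at some puncture has pairwise distinct eigenvalues.
\end{enumerate}
Then, for every prime $p\neq l$, every embedding $E\to\overline\Q_p$ and every $s\in S(\overline\Q_p)$, the stalk $\cF_s$ is monodromy-pure of weight $i$.
\end{prop}

\begin{proof}
In case (1), after a finite extension of $E$, the constituents of $\cF_t$ are characters. They occur in the cohomology of a proper smooth variety, so they are Hodge-Tate at the places above $l$. Hence they come from algebraic Hecke characters (\cite{Serre}, Chapter III). These characters have weight $i$, as one sees at the places of good reduction. So $\cF_t$ is pure of weight $i$ at every finite place not above $l$, and Theorem \ref{MainTheorem} (2) applies.

In case (2), the local monodromy is semisimple and quasi-unipotent, so it has finite order. After pull-back to a ramified cover, $\cF$ extends to a lisse sheaf across a point $t$ above the puncture, and the extension is of geometric origin in our sense. An open subgroup of the local Galois group commutes with the local monodromy, so it preserves each eigenline. Thus $\cF_t$ is potentially a sum of characters.

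By semistable reduction in characteristic zero and the weight spectral sequence, these characters occur, up to twist, in the cohomology of smooth projective varieties over a number field. So they again come from algebraic Hecke characters. They have weight $i$ by \cite{WeilII}, 1.8.10, applied at almost all places. We conclude as before.
\end{proof}

In the situation of Proposition \ref{NumberFields}, let $s$ be a closed point of $S$. At every finite place not above $l$, the inertia invariants of $\cF_s$ have weights at most $i$. Hence all poles of the corresponding local $L$-factor have real part at most $i/2$, including at the places where the whole family has bad reduction.

\end{document}
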